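\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcounter{theoremintro}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{theoremi}[theoremintro]{Theorem}

\newcommand{\sL}{{\mathscr L}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fA}{{\mathsf A}}
\newcommand{\fS}{{\mathsf S}}
\newcommand{\Fb}{{\mathbb F}}
\newcommand{\Eb}{{\mathbb E}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Nb}{{\mathbb N}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\begin{document}

\title[Property (T) for dynamical alternating groups]{Property (T) for dynamical alternating groups of measure-preserving actions}
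\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the topological full group of a minimal action on the Cantor set can have property (T) in the presence of an invariant probability measure. We consider the topologically free actions on $\Fb_p^\Nb$ generated by the finitely supported translations and a countable group of automorphisms normalizing them. For every such action we prove that the topological full group has property (T) if and only if the alternating group does, if and only if the group measure space II$_1$ factor does. This produces continuum many infinite simple Kazhdan groups that are locally embeddable into finite groups (LEF), and hence sofic. Every countable LEF group embeds into one of them. One of these groups is a limit of finite alternating groups, which gives a proof without character estimates of Kassabov's expansion theorem for the groups $\Alt (8^m)$.
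\end{abstract}

\maketitle

\section{Introduction}

Since the work of Connes \cite{Con80} and Connes and Jones \cite{ConJon85}, property (T) has stood opposite to central sequences in the theory of II$_1$ factors. A factor with property Gamma or the McDuff property has many almost central elements that are far from the scalars. In a factor with property (T), every almost central vector in every bimodule is close to a central one. For an ICC group $G$ the factor $\sL G$ has property (T) precisely when $G$ does. Property (T) also limits the ways in which a group can be approximated by finite objects. Kirchberg proved that a Kazhdan group with the factorization property is residually finite \cite{Kir94}, which led Ozawa to ask whether an infinite simple Kazhdan group can be hyperlinear or sofic (see Section~9 of \cite{Pes08}). Thom found a Kazhdan group that is not residually finite but is locally embeddable into finite groups (LEF), although his example is far from simple \cite{Tho10}.

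Topological dynamics supplies simple groups on which such properties can be tested. A minimal action $\Gamma\curvearrowright X$ on the Cantor set has a topological full group $[[\Gamma\curvearrowright X]]$, and inside it lies Nekrashevych's simple alternating group $\fA (\Gamma ,X)$ \cite{Nek19}. For $\Gamma = \Zb$ these groups are LEF \cite{GriMed14} and amenable \cite{JusMon13}. For $\Gamma = \Zb^2$ they need not be amenable \cite{EleMon13}. Still, for topologically free actions of infinite amenable groups, Kerr and Tucker-Drob showed that $\sL\fA (\Gamma ,X)$ has property Gamma \cite{KerTuc23}, and Kerr and Petrakos showed that it is McDuff \cite{KerPet23}. In the direction of rigidity, Matte Bon obtained fixed point theorems for actions of certain full groups on cube complexes \cite{Mat18}. Very recently Fournier-Facio, Sauer, and Schesler established property (T) for higher Brin--Thompson groups, together with the failure of soficity and hyperlinearity \cite{FouSauSch26}. The Brin--Thompson groups compress clopen sets and preserve no probability measure. To our knowledge there has been no example of a Kazhdan full group for a minimal action with an invariant probability measure, which is the setting of the results on approximation and central sequences above.

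In this paper we construct such examples, and we determine exactly when property (T) holds within a natural class of affine actions. Fix a prime $p$ and let $X$ be the compact group $\Fb_p^\Nb$, with Haar measure $\mu$. Write $D$ for the subgroup of finitely supported sequences and $M$ for the space of continuous linear functionals $X\to\Fb_p$, that is, the Pontryagin dual of $X$. Let $\Lambda$ be a countable group of continuous automorphisms of $X$ which leave $D$ invariant. Then $D\rtimes\Lambda$ acts on $X$ by the maps $x\mapsto\lambda x + d$. We call this the {\it affine action} associated to $\Lambda$. Since $D$ is dense, the action is minimal and $\mu$ is its only invariant Borel probability measure.

\begin{theoremi}\label{T-main}
Let $\Gamma = D\rtimes\Lambda\curvearrowright X$ be a topologically free affine action. Then the following are equivalent:
\begin{enumerate}[label=(\roman*)]
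\item the topological full group $[[\Gamma\curvearrowright X]]$ has property (T),
\item the alternating group $\fA (\Gamma ,X)$ has property (T),
\item the II$_1$ factor $L^\infty (X,\mu )\rtimes\Gamma$ has property (T),
\item the group $(M\times D)\rtimes\Lambda$ has property (T).
\end{enumerate}
\end{theoremi}

Thus within this one class the factor $\sL\fA (\Gamma ,X)$ is McDuff when $\Lambda$ is amenable, by \cite{KerPet23}, and has property (T) exactly when the crossed product does.

Condition (iv) can be checked using known results on elementary matrix groups. Let $H$ be an infinite finitely generated group. The group $\EL_3 (\Fb_2 [H])$ generated by the elementary matrices over the group ring acts on $(\Fb_2^3 )^H$ by left convolution. We write $G_H$ for the topological full group of the affine action
\[
\Fb_2 [H]^3 \rtimes \EL_3 (\Fb_2 [H]) \curvearrowright (\Fb_2^3 )^H .
\]

\begin{theoremi}\label{T-LEF}
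For every infinite finitely generated group $H$, the group $G_H$ is an infinite simple group with property (T), and it is LEF whenever $H$ is LEF. Every countable LEF group embeds into $G_H$ for some LEF group $H$. Among the factors $\sL G_H$ there are continuum many pairwise nonisomorphic II$_1$ factors with property (T) that embed into an ultrapower of the hyperfinite II$_1$ factor.
\end{theoremi}

In particular Ozawa's question has a positive answer, already among topological full groups. We do not claim priority for the bare existence of simple sofic Kazhdan groups, which can also be approached through elementary matrix groups over simple rings. The embedding statement should be compared with that of Kionke and Schesler, who embedded finitely generated residually finite groups into finitely generated simple LEF groups \cite{KioSch23}.

The main implication in Theorem~\ref{T-main} is (iv)$\Rightarrow$(i). The difficulty is that (iv) concerns only linear data, while the full group contains the group $V$ of all permutations of the values of finitely many coordinates. We must show that an almost invariant vector is uniformly almost invariant under $V$. Fourier analysis gives this for permutations of the coordinates. It also gives it for arbitrarily long products of copies of a single quadratic map, placed on disjoint blocks of coordinates. These elements generate $V$ up to finite index, but word length estimates give no uniform control. We therefore push the blocks off to infinity. The resulting tail projections are central in the von Neumann algebra generated by $V$. This allows us to impose invariance under one generator after another without losing the invariance already gained. Copying one element across many tensor factors is the device by which central sequences are built in \cite{KerPet23}, and here it becomes a source of rigidity. Our use of the tail is in the tradition of St{\o}rmer's work on symmetric states \cite{Sto69}.

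The argument uses infinitely many coordinates in an essential way. It nevertheless has a consequence for finite groups, because property (T) is an open condition on marked groups.

\begin{theoremi}\label{T-expander}
Let $S$ be a finite generating set of $G_\Zb$. For all large $m$ there is a generating family $S_m$ of $\Alt (8^m )$, indexed by $S$, such that the marked groups $(\Alt (8^m ),S_m )$ converge to $(G_\Zb ,S)$ and their Cayley graphs form a family of expanders.
\end{theoremi}

That the alternating groups can be made into expanders is a theorem of Kassabov \cite{Kas07b}, whose proof relies on character estimates. His generators were expressed through reversible logic gates in \cite{CheEtAl24}. Kazhdan groups of polynomial automorphisms with large alternating quotients were constructed, by a different method, in \cite{CapKas23,BarKas23}. We use none of these results. What is new in Theorem~\ref{T-expander} is the argument and the simple Kazhdan limit.

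Our actions are topologically free and essentially free, but they are not free. We do not know whether there is a free minimal action with an invariant probability measure whose alternating group has property (T). We also do not know whether every countable sofic group embeds into a sofic Kazhdan group.

Section~\ref{S-main} contains the background material and the proof of Theorem~\ref{T-main}. Theorems~\ref{T-LEF} and \ref{T-expander} are proved in Sections~\ref{S-LEF} and \ref{S-expander}.

\section{Proof of Theorem~\ref{T-main}}\label{S-main}

Let $\pi$ be a unitary representation of a countable group $G$. For a vector $\xi$ and a set $B\subseteq G$ put
\[
|B|_\xi = \sup_{g\in B} \| \pi (g)\xi - \xi \| .
\]
When $B$ is a subgroup we write $P_B$ for the projection onto the $B$-invariant vectors. Since $P_B \xi$ lies in the closed convex hull of $\pi (B)\xi$, we have
\begin{equation}\label{E-hull}
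\| \xi - P_B \xi \| \leq |B|_\xi \leq 2\| \xi - P_B \xi \| .
\end{equation}
A sequence of unit vectors $\xi_k$ in representations $\pi_k$ of $G$ is {\it almost invariant} if $\| \pi_k (g)\xi_k - \xi_k \| \to 0$ for every $g\in G$. We call a set $B\subseteq G$ {\it rigid} if $|B|_{\xi_k} \to 0$ for every almost invariant sequence. This is Cornulier's relative property (T) for subsets \cite{Cor06}. For subgroups it is the usual relative property (T) \cite{Jol05}, and $G$ has property (T) if and only if it is rigid in itself. Finite sets are rigid. Rigidity passes to subsets, inverses, finite unions, finite products, and images under homomorphisms. See \cite{BekHarVal08} for general background.

We will need the following criterion of Ioana \cite{Ioa10} and Cornulier and Tessera \cite{CorTes11}. Let a countable group $L$ act by automorphisms on a countable Abelian group $A$. Then $A$ fails to be rigid in $A\rtimes L$ if and only if there are Borel probability measures $\nu_k$ on $\widehat{A}$ such that
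\begin{equation}\label{E-measures}
\nu_k (\{ 0\} ) = 0, \qquad \nu_k \to\delta_0 \text{ weak}^* , \qquad \| s_* \nu_k - \nu_k \| \to 0 \text{ for all } s\in L .
\end{equation}

For an action $\Gamma\curvearrowright X$ on the Cantor set, $[[\Gamma\curvearrowright X]]$ consists of the homeomorphisms that agree near each point with some element of $\Gamma$. Suppose that $U$, $\gamma U$, and $\gamma' U$ are pairwise disjoint clopen sets. Permuting them cyclically by $\gamma$, $\gamma' \gamma^{-1}$, and $\gamma'^{-1}$, and fixing all other points, defines an element of the full group. These elements generate $\fA (\Gamma ,X)$. It is a normal subgroup of $[[\Gamma\curvearrowright X]]$, and it is simple when the action is minimal \cite{Nek19}. Our commutator convention is $[g,h] = ghg^{-1} h^{-1}$.

For the rest of the section $\Gamma = D\rtimes\Lambda\curvearrowright X$ is a topologically free affine action, $G = [[\Gamma\curvearrowright X]]$, and $\Fb = \Fb_p$. We write $e_i$ for the standard basis vectors of $D$ and $e_i^* \in M$ for the coordinate functionals. The group $\Sym (\Fb^n )$ acts on $X$ through the first $n$ coordinates. Set
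\[
V = \bigcup_n \Sym (\Fb^n ), \qquad V^+ = \bigcup_n \Alt (\Fb^n ) .
\]
Then $V$ is the subgroup of $G$ consisting of the homeomorphisms that are locally translations by elements of $D$. The subgroup $V^+$ has index at most two in $V$, and it equals $V$ when $p=2$. It is generated by $3$-cycles of cylinder sets and so lies in $\fA (\Gamma ,X)$. Any two clopen sets of the same measure are in the same $V$-orbit.

Let $\fS\subseteq V$ be the group of finitely supported permutations of the coordinates. For $j\in\Nb$ define $\alpha_j ,\theta_j \in V$ by
\[
\alpha_j (x) = x + e_{3j} , \qquad \theta_j (x) = x + x_{3j-2} \, x_{3j-1} \, e_{3j} .
\]
Let $L_\alpha$ be the group generated by all of the $\alpha_j$, and $L_\theta$ the group generated by all of the $\theta_j$. Let $W$ be the group generated by $\fS$, $\alpha_1$, and $\theta_1$. The first lemma is a version of the well-known universality of the Toffoli gate \cite{Tof80}.

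\begin{lemma}\label{L-generation}
The group $W$ contains $V^+$.
\end{lemma}

\begin{proof}
For a locally constant function $f:X\to\Fb$ that does not depend on $x_i$, put $g_{i,f} (x) = x + f(x)e_i$. We claim that $g_{i,f} \in W$. Every such $f$ is a polynomial in variables other than $x_i$, and $g_{i,f+f'} = g_{i,f} g_{i,f'}$. It is therefore enough to treat monomials, which we do by induction on the degree. The element $g_{i,1}$ is conjugate to $\alpha_1$ under $\fS$. Now let $x_j f$ be a monomial not involving $x_i$, and choose $k\notin\{ i,j\}$ such that $x_k$ does not occur in $f$. Then $a = g_{k,f}$ belongs to $W$ by induction, and $b = g_{i,x_j x_k}$ is conjugate to $\theta_1$ under $\fS$. Since $b^{-1} a^{-1} ba = g_{i,x_j f}$, the claim follows.

For $n\geq 2$ the group $W\cap\Sym (\Fb^n )$ thus contains the $2$-transitive group $\Fb^n \rtimes\SL_n (\Fb )$. It also contains a $p$-cycle supported on the first coordinate axis and a $p$-cycle supported on the second. These supports meet in one point, so the commutator of the two cycles is a $3$-cycle. By Jordan's theorem, a primitive permutation group containing a $3$-cycle contains the alternating group.
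\end{proof}

The next estimate is the main point of the proof.

\begin{proposition}\label{P-tail}
For every unitary representation $\pi$ of $V$ and every vector $\xi$,
\[
\| \xi - P_W \xi \| \leq |\fS |_\xi + |L_\alpha |_\xi + |L_\theta |_\xi .
\]
\end{proposition}

\begin{proof}
Let $\beta$ stand for $\alpha$ or $\theta$. Let $Q_{\beta ,n} \in\pi (V)''$ be the projection onto the vectors fixed by $\beta_j$ for every $j\geq n$. These projections increase with $n$, and we write $Q_\beta$ for their strong limit. Each element of $V$ involves only finitely many coordinates, and so it commutes with $Q_{\beta ,n}$ for all large $n$. Hence $Q_\alpha$ and $Q_\theta$ lie in the centre of $\pi (V)''$.

Set $\zeta = Q_\alpha Q_\theta P_\fS \xi$. By centrality, $\zeta$ is $\fS$-invariant and lies in the ranges of both $Q_\alpha$ and $Q_\theta$. Since $\beta_n$ is conjugate to $\beta_1$ under $\fS$,
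\[
\| \pi (\beta_1 )\zeta - \zeta \| = \| \pi (\beta_n )\zeta - \zeta \| \leq 2\| \zeta - Q_{\beta ,n} \zeta \| \to 0
\]
as $n\to\infty$. Thus $\zeta$ is fixed by $\alpha_1$ and $\theta_1$, and hence by $W$. Finally,
\[
\| \xi - \zeta \| \leq \| \xi - Q_\alpha \xi \| + \| \xi - Q_\theta \xi \| + \| \xi - P_\fS \xi \| .
\]
As $Q_\beta \geq Q_{\beta ,1} = P_{L_\beta}$, the result follows from (\ref{E-hull}).
\end{proof}

To apply this we have to show that $\fS$ and $L_\theta$ are rigid in $G$. We will use the standard bound on the bias of a multilinear form.

\begin{lemma}\label{L-multilinear}
Let $r\leq 3$, let $E_1 ,\dots ,E_r$ be finite vector spaces over $\Fb$, and let $A$ be an Abelian group. Let $b:E_1 \times\cdots\times E_r \to A$ be a homomorphism in each variable, and suppose that its image $B$ generates $A$. Then $|A|_\xi \leq 2p|B|_\xi$ for every vector $\xi$ in a unitary representation $\pi$ of $A$.
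\end{lemma}

\begin{proof}
The group $A$ is finite with exponent dividing $p$. If $\chi$ is a nontrivial character of $A$ then $\chi\circ b = \exp (2\pi i\varphi /p)$ for a nonzero multilinear form $\varphi$. By induction on $r$, the form $\varphi$ is nonzero on a proportion at least $(1-1/p)^r \geq 1/8$ of all tuples. On those tuples $|\chi\circ b - 1|\geq 2\sin (\pi /p)\geq 4/p$. Decomposing $\xi$ into eigenvectors and averaging over all tuples $z$, we get
\[
|B|_\xi^2 \geq \Eb_z \| \pi (b(z))\xi - \xi \|^2 \geq \frac{2}{p^2} \| \xi - P_A \xi \|^2 .
\]
Now apply (\ref{E-hull}).
\end{proof}

\begin{lemma}\label{L-lift}
For all $\lambda\in\Lambda$ and $n\in\Nb$ there are an $m\geq n$ and a $v\in\GL_m (\Fb )\subseteq V$ such that $\lambda' = v^{-1} \lambda$ satisfies $\lambda' e_i = e_i$ and $e_i^* \circ\lambda' = e_i^*$ for $i=1,\dots ,n$.
\end{lemma}

\begin{proof}
Choose $m\geq n$ so that the vectors $d_i = \lambda e_i$ and the functionals $\ell_i = e_i^* \circ\lambda^{-1}$, for $i\leq n$, are supported on the first $m$ coordinates. We have $\ell_i (d_j ) = \delta_{ij}$. So $d_1 ,\dots ,d_n$, followed by a basis of $\Fb^m \cap\bigcap_i \ker\ell_i$, is a basis of $\Fb^m$. Let $v$ send the standard basis to this one. Then $ve_i = d_i$ and $e_i^* \circ v^{-1} = \ell_i$ for $i\leq n$, as required.
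\end{proof}

\begin{proposition}\label{P-rigid}
If $M\rtimes\Lambda$ and $D\rtimes\Lambda$ have property (T), then $V$ is rigid in $G$.
\end{proposition}

\begin{proof}
For $d\in D$ and $\ell\in M$ with $\ell (d) = 0$, write $T(d,\ell )\in V$ for the transvection $x\mapsto x + \ell (x)d$. Put
\[
D_1 = \{ d\in D : e_1^* (d) = 0\} , \qquad M_1 = \{ \ell\in M : \ell (e_1 ) = 0\} .
\]
Let $\Lambda_1$ be the group of all linear maps in $G$ that fix $e_1$ and $e_1^*$. Elements of $G$ preserve the orbit $\Gamma 0 = D$, so $\Lambda_1$ acts on both $D_1$ and $M_1$.

We first show that $M_1$ is rigid in $M_1 \rtimes\Lambda_1$. Its dual group is $\{ x\in X : x_1 = 0\}$, with the natural action of $\Lambda_1$. Suppose that this dual carries measures $\nu_k$ satisfying (\ref{E-measures}) for $\Lambda_1$, and regard them as measures on $X = \widehat{M}$. Given $\lambda\in\Lambda$, use Lemma~\ref{L-lift} to write $\lambda = v\lambda'$ with $\lambda' \in\Lambda_1$ and $v\in\GL_m (\Fb )$. The map $v$ is the identity on a neighbourhood of $0$, and so $\| v_* \nu_k - \nu_k \| \to 0$. Therefore
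\[
\| \lambda_* \nu_k - \nu_k \| \leq \| \lambda'_* \nu_k - \nu_k \| + \| v_* \nu_k - \nu_k \| \to 0 .
\]
Thus (\ref{E-measures}) holds for $\Lambda$, contradicting property (T) for $M\rtimes\Lambda$. The dual action of $v$ on $\widehat{D}$ is likewise the identity near $0$. So the same argument, with $\widehat{D_1}$ regarded as the annihilator of $e_1$ in $\widehat{D}$, shows that $D_1$ is rigid in $D_1 \rtimes\Lambda_1$.

The maps $\ell\mapsto T(e_1 ,\ell )$ on $M_1$ and $d\mapsto T(d,e_1^* )$ on $D_1$ extend to homomorphisms from these two semidirect products into $G$. Their images are therefore rigid in $G$. If $d\in D_1$, $\ell\in M_1$, and $\ell (d) = 0$, then
\[
T(d,\ell ) = [T(d,e_1^* ),T(e_1 ,\ell )] .
\]
Hence the set of all such $T(d,\ell )$ is rigid.

For disjoint finite sets $J,K\subseteq\Nb$, let $\cU_{J,K}$ be the Abelian group of maps that add to $x|_J$ a linear function of $x|_K$. It is generated by the $T(d,\ell )$ with $d$ supported on $J$ and $\ell$ supported on $K$, and these are additive in each of $d$ and $\ell$. The constant in Lemma~\ref{L-multilinear} does not depend on $J$ or $K$. So the union $\cU'$ of the groups $\cU_{J,K}$ with $1\notin J\cup K$ is rigid.

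Next we treat $\fS$. Let $J,K\subseteq\Nb\setminus\{ 1\}$ be disjoint finite sets, identified by a bijection. The map of $\Fb^J \oplus\Fb^K$ given in block form by
\[
w = \begin{pmatrix} 0&1\\ -1&0 \end{pmatrix}
= \begin{pmatrix} 1&1\\ 0&1 \end{pmatrix}
\begin{pmatrix} 1&0\\ -1&1 \end{pmatrix}
\begin{pmatrix} 1&1\\ 0&1 \end{pmatrix}
\]
is a product of three elements of $\cU'$, and $w^2$ changes the signs of the coordinates in $J\cup K$. So the sign changes on subsets of $\Nb\setminus\{ 1\}$ of even size form a rigid set. Multiplying by the sign change at the coordinate $2$ accounts for subsets of odd size. Composing $w$ with the sign change on $K$ gives the exchange of $J$ and $K$. Thus the involutions in the stabilizer $\fS'$ of $1$ in $\fS$ form a rigid set. Every permutation of a finite set is a product of two elements of order at most two, and $\fS = \fS' \cup\fS' (1\;2)\fS'$. We conclude that $\fS$ is rigid. By conjugation, so is the union $\cU$ of all of the groups $\cU_{J,K}$.

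Now let $J,K,K' \subseteq\Nb$ be pairwise disjoint finite sets. For $d$, $\ell$, and $\ell'$ supported on $J$, $K$, and $K'$ respectively, define
\[
q(d,\ell ,\ell' )(x) = x + \ell (x)\ell' (x)d .
\]
These maps commute with one another, and $q$ is additive in each variable. Suppose that none of $d,\ell ,\ell'$ is zero. A single element of $\cU$ involving only the coordinates in $J$ carries $d$ to a multiple of a basis vector. In the same way $\ell$ and $\ell'$ can be carried to multiples of coordinate functionals by elements of $\cU$ involving only $K$ and $K'$. Hence $q(d,\ell ,\ell' )$ is conjugate to one of the $p$ powers of $\theta_1$ by an element of the rigid set $\fS\,\cU^3$. So the maps $q(d,\ell ,\ell' )$, taken over all $J,K,K'$, form a rigid set. By Lemma~\ref{L-multilinear}, so does the union over $J,K,K'$ of the Abelian groups that they generate. This union contains $L_\theta$.

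Finally, $L_\alpha$ is rigid because it lies in the Kazhdan subgroup $D\rtimes\Lambda$ of $G$. Proposition~\ref{P-tail} and (\ref{E-hull}) now show that $W$ is rigid. By Lemma~\ref{L-generation} it has finite index in $V$, and so $V$ is rigid.
\end{proof}

The passage from $V$ to $G$ requires an estimate that is uniform over all finite powers of $\Lambda$. For $s\in\Lambda$ and a set $U$, we write $s_U$ for the $\Lambda$-valued function equal to $s$ on $U$ and to $1$ elsewhere.

\begin{lemma}\label{L-powers}
Suppose that $\Lambda$ has property (T). Then there are a finite set $S\subseteq\Lambda$ and a $C>0$ such that
\[
|\Lambda^Y |_\xi \leq C\max_{s\in S} \max_{U\subseteq Y} \| \pi (s_U )\xi - \xi \|
\]
for every finite set $Y$ and every vector $\xi$ in a unitary representation $\pi$ of $\Lambda^Y$.
\end{lemma}

\begin{proof}
Choose a finite set $S$ and a $\kappa > 0$ such that $\sum_{s\in S} \| \rho (s)\zeta - \zeta \|^2 \geq \kappa^2 \| \zeta \|^2$ for all vectors $\zeta$ in all representations $\rho$ of $\Lambda$ without nonzero invariant vectors. For $y\in Y$ let $P_y$ be the projection onto the vectors fixed by the $y$th copy of $\Lambda$. These projections are central in $\pi (\Lambda^Y )''$. Order $Y$ and put $E_y = (1-P_y )\prod_{y' < y} P_{y'}$. The $E_y$ are pairwise orthogonal central projections with sum $1 - P_{\Lambda^Y}$.

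Let $U$ be a uniformly random subset of $Y$. Then $U\triangle\{ y\}$ is also uniformly distributed, and $s_{U\triangle\{ y\}} s_U^{-1} = s_{\{ y\}}^{\pm 1}$. Hence
\[
\kappa^2 \| E_y \xi \|^2 \leq \sum_{s\in S} \| E_y (\pi (s_{\{ y\}} )\xi - \xi )\|^2
\leq 4\sum_{s\in S} \Eb_U \| E_y (\pi (s_U )\xi - \xi )\|^2 .
\]
Summing over $y$ and applying (\ref{E-hull}) gives the result with $C = 4|S|^{1/2} /\kappa$.
\end{proof}

By topological freeness, each $g\in G$ agrees near a given point $x$ with a unique element of $\Gamma$. Write $\partial g(x)\in\Lambda$ for the $\Lambda$-component of this element. Then $\partial g$ belongs to the group $C(X,\Lambda )$ of locally constant functions, and
\[
\partial (gh)(x) = \partial g(hx)\,\partial h(x) .
\]
In particular, $\partial g = \partial h$ if and only if $g\in Vh$.

By an {\it $n$-cylinder} we mean a subset of $X$ obtained by prescribing the first $n$ coordinates. Let $G_n$ be the group of all $g\in G$ such that every $n$-cylinder is $g$-invariant and $\partial g$ is constant on it. Then $\partial :G_n \to\Lambda^{\Fb^n}$ is a homomorphism with kernel $V\cap G_n$. It is surjective. Indeed, the element $\lambda'$ in Lemma~\ref{L-lift} preserves each $n$-cylinder and satisfies $\partial\lambda' \equiv\lambda$, and we may use a different such element on each cylinder. It follows that
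\begin{equation}\label{E-decomposition}
\text{every $g\in G$ belongs to $VG_n$ for all large $n$.}
\end{equation}

\begin{lemma}\label{L-abelian}
The quotient $G/\fA (\Gamma ,X)$ is Abelian. It is trivial if $p=2$ and $\Lambda$ is perfect.
\end{lemma}

\begin{proof}
An element of $G_n$ is the product of its restrictions to the $n$-cylinders, and $V$ is generated by transpositions of arbitrarily small cylinders. By (\ref{E-decomposition}), $G$ is thus generated by elements supported in clopen sets of measure at most $1/4$. Given two such elements, we can conjugate one of them by an element of $V^+ \subseteq\fA (\Gamma ,X)$ so that their supports become disjoint. Their images in the quotient therefore commute.

If $p=2$ then $V = V^+$ has trivial image in the quotient. The image of $G_n$ is then an Abelian quotient of $\Lambda^{\Fb^n}$, and so it is trivial when $\Lambda$ is perfect.
\end{proof}

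\begin{proof}[Proof of Theorem~\ref{T-main}]
(iv)$\Rightarrow$(i). The quotients $M\rtimes\Lambda$, $D\rtimes\Lambda$, and $\Lambda$ all have property (T). Let $(\pi_k ,\xi_k )$ be an almost invariant sequence for $G$ and put $\eta_k = P_V \xi_k$. By Proposition~\ref{P-rigid} we have $\| \xi_k - \eta_k \| \to 0$, so it suffices to prove that $|G|_{\eta_k} \to 0$.

Since $\eta_k$ is $V$-invariant, the number $\| \pi_k (g)\eta_k - \eta_k \|$ depends only on $f = \partial g$. We denote it by $N_k (f)$. For all $f,f' \in C(X,\Lambda )$ and $v\in V$ we have
\[
N_k (ff' )\leq N_k (f) + N_k (f' ), \quad N_k (f^{-1} ) = N_k (f), \quad N_k (f\circ v) = N_k (f) .
\]
For the first two relations, lift $f$ and $f'$ to a common $G_n$. For the third, note that $\partial (gv) = \partial g\circ v$. In particular $N_k (s_U )$ depends on the clopen set $U$ only through $\mu (U)$. We also know that $N_k (f)\to 0$ for each fixed $f$.

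For every $n$ the group $\Lambda^{\Fb^n} \cong G_n /(V\cap G_n )$ acts on the space of $(V\cap G_n )$-invariant vectors, and this space contains $\eta_k$. By Lemma~\ref{L-powers},
\[
|G|_{\eta_k} = \sup_f N_k (f) \leq C\max_{s\in S} \sup_U N_k (s_U ) ,
\]
where $U$ ranges over the clopen sets. So we fix $s\in\Lambda$ and show that $\sup_U N_k (s_U )\to 0$. Let $Z$ be a fixed clopen set of measure $1/p$.

If $\mu (U)\leq 1/p$ then $U = U_1 \cap U_2$ for some clopen sets $U_1$ and $U_2$ of measure $1/p$. For $a,b\in\Lambda$ we have $[a,b]_U = [a_{U_1} ,b_{U_2} ]$, and hence
\[
N_k ([a,b]_U )\leq 2N_k (a_Z ) + 2N_k (b_Z ) .
\]
The Abelianization of $\Lambda$ is finite, so there is an integer $m\geq p$ such that $s^m$ is a product of commutators. Therefore
\[
\delta_k := \sup_{\mu (U)\leq 1/p} N_k ((s^m )_U ) \to 0 .
\]

Suppose next that $\mu (U)\in m\Zb [1/p]$. Partition $U$ into clopen sets $B_1 ,\dots ,B_m$ of equal measure, which is at most $1/p$. For each $i\geq 2$ choose a clopen set $C_i$ which is disjoint from $B_1 \cup B_i$ and has measure $1/p - \mu (B_1 )$. Then
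\[
s_U = (s^m )_{B_1} \prod_{i=2}^m s_{B_i \cup C_i} \, s_{B_1 \cup C_i}^{-1} ,
\]
and so $N_k (s_U )\leq\delta_k + 2mN_k (s_Z )$.

Finally, the group $\Zb [1/p]/m\Zb [1/p]$ is finite. So there are clopen sets $Z_1 ,\dots ,Z_r$ such that the measure of every clopen set $U$ is congruent modulo $m\Zb [1/p]$ to some $\mu (Z_j )$. Choose a clopen set $U'$ of measure $\mu (Z_j )$ that either contains $U$ or is contained in it. Then $s_U = s_{U'} s_{U\triangle U'}^{\pm 1}$ and $\mu (U\triangle U' )\in m\Zb [1/p]$. It follows that
\[
\sup_U N_k (s_U ) \leq \max_j N_k (s_{Z_j} ) + \delta_k + 2mN_k (s_Z ) \to 0 .
\]

(i)$\Rightarrow$(ii). By Lemma~\ref{L-abelian} the quotient $G/\fA (\Gamma ,X)$ is an Abelian Kazhdan group, and hence is finite. Property (T) passes to subgroups of finite index.

(ii)$\Rightarrow$(iii). The fixed point set of a nontrivial element of $\Gamma$ is either empty or a coset of a closed subgroup. This subgroup is not open, by topological freeness, and so it is null. The action is thus essentially free and ergodic, and $N = L^\infty (X,\mu )\rtimes\Gamma$ is a II$_1$ factor. If $g\in G$ agrees with $\gamma_i$ on the members $U_i$ of a clopen partition, put $u_g = \sum_i u_{\gamma_i} 1_{U_i}$. This defines a unitary representation of $G$ in $N$. Let $P$ be the von Neumann algebra generated by the $u_g$ with $g\in\fA (\Gamma ,X)$. We claim that $P=N$.

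The translations by $\Fb^n$ and the indicator functions of the $n$-cylinders generate a matrix algebra $M_{p^n} \subseteq N$. In it $\Alt (\Fb^n )$ acts by its permutation representation. For $p^n \geq 4$ this is the sum of the trivial representation and a nontrivial irreducible one. Thus $P$ contains $q_n M_{p^n} q_n$ for a projection $q_n$ of trace $1 - p^{-n}$. Letting $n\to\infty$, we see that $P$ contains every $M_{p^n}$, and in particular contains $L^\infty (X,\mu )$. Now let $\gamma\in\Gamma\setminus\{ 1\}$. Almost every point has a clopen neighbourhood $U$ such that $U$, $\gamma U$, and $U+d$ are pairwise disjoint for some $d\in D$. The associated generator $g$ of $\fA (\Gamma ,X)$ satisfies $u_\gamma 1_U = u_g 1_U \in P$. Hence $u_\gamma \in P$, proving the claim.

In any $N$-bimodule, a unit vector that almost commutes with the $u_g$ for $g$ in a finite Kazhdan set of $\fA (\Gamma ,X)$ is close to a vector that commutes with $u_g$ for all $g\in\fA (\Gamma ,X)$. By the claim, the latter vector is $N$-central. So $N$ has property (T).

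(iii)$\Rightarrow$(iv). This is the argument of \cite{ConJon85}, applied to a twisted group algebra. Put $\Sigma = (M\times D)\rtimes\Lambda$. For $\sigma = (\ell ,d,\lambda )\in\Sigma$ set $w_\sigma = \exp (2\pi i\ell /p)u_d u_\lambda \in N$. These unitaries form both a projective representation of $\Sigma$ and an orthonormal basis of $L^2 (N)$. Let $(\pi_k ,\xi_k )$ be an almost invariant sequence for $\Sigma$. By Fell absorption, the formula
\[
\Phi_k (w_\sigma ) = \langle \pi_k (\sigma )\xi_k ,\xi_k \rangle w_\sigma
\]
defines trace-preserving normal unital completely positive maps on $N$. They converge to the identity pointwise in the trace norm. Property (T) for $N$ makes this convergence uniform on the unit ball (see \cite{ConJon85} and Section~4 of \cite{Pop06}). Hence $\langle \pi_k (\sigma )\xi_k ,\xi_k \rangle\to 1$ uniformly in $\sigma$, and $\Sigma$ has property (T).
\end{proof}

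\section{Proof of Theorem~\ref{T-LEF}}\label{S-LEF}

A group is {\it LEF} if for every finite symmetric set $\Omega$ containing the identity there is a map $g\mapsto\bar{g}$ from $\Omega^2$ to a finite group which is injective on $\Omega$ and satisfies $\overline{gh} = \bar{g}\bar{h}$ for all $g,h\in\Omega$. A countable group is LEF if and only if it embeds into an algebraic ultraproduct of a sequence of finite groups. LEF groups are sofic, and so their von Neumann algebras embed into an ultrapower of the hyperfinite II$_1$ factor \cite{Pes08}.

We use two theorems about an arbitrary finitely generated unital ring $R$. Ershov and Jaikin-Zapirain proved that $\EL_3 (R)$ has property (T) \cite{ErsJai10}. Kassabov, extending results of Burger and Shalom, proved that the pair $(R^2 \rtimes\EL_2 (R),R^2 )$ has relative property (T) \cite{Kas07a}. It follows that $R^3 \rtimes\EL_3 (R)$ has property (T), since it is the product of three rigid subgroups, namely two copies of $R^2$ and $\EL_3 (R)$.

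Let $H$ be an infinite finitely generated group. Put $R = \Fb_2 [H]$, $\Lambda = \EL_3 (R)$, and $X = (\Fb_2^3 )^H$. An element $a\in R$ acts on functions $H\to\Fb_2$ by
\[
(ax)(k) = \sum_{h\in H} a(h)x(h^{-1} k) ,
\]
and $\Lambda$ acts on $X$ accordingly. After enumerating $\{ 1,2,3\}\times H$ we are in the setting of Theorem~\ref{T-main}, with $D = R^3$.

The action is topologically free. Indeed, if $\lambda\neq 1$ then the image of $\lambda - 1$ contains a nonzero finitely supported function and is invariant under right translation by the infinite group $H$. This image is therefore infinite, and so $\ker (\lambda - 1)$ is not open. The fixed point set of $x\mapsto\lambda x + d$ is either empty or a coset of this kernel, while nontrivial translations have no fixed points.

\begin{lemma}\label{L-LEF}
If $H$ is LEF then so is $G_H$.
\end{lemma}

\begin{proof}
For $g\in G_H$ and $x\in X$, let $c(g,x)\in R^3 \rtimes\Lambda$ be the unique affine map that agrees with $g$ near $x$. Then $c(gh,x) = c(g,hx)c(h,x)$. Let $\Omega\subseteq G_H$ be a finite symmetric set containing the identity. Choose a finite symmetric set $K\subseteq H$ containing the identity, large enough that
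\begin{enumerate}[label=(\alph*)]
\item for $g\in\Omega^2$, the map $c(g,x)$ depends only on $x|_K$, and all entries of its matrix and of its translation vector are supported in $K$,
\item the maps $x\mapsto (gx)|_K$ for $g\in\Omega$ are pairwise distinct.
\end{enumerate}
By (a), the maps in (b) depend only on $x|_{K^2}$.

Take a finite group $Q$ and an injection $\phi :K^2 \to Q$ with $\phi (hk) = \phi (h)\phi (k)$ for all $h,k\in K$. Extend $\phi$ linearly to the elements of $R$ supported in $K^2$, and entrywise to matrices and vectors. For $y\in (\Fb_2^3 )^Q$ let $\hat{y} \in X$ be equal to $y\circ\phi$ on $K^2$ and to zero elsewhere. For $g\in\Omega^2$ define
\begin{equation}\label{E-finite}
\bar{g} y = \phi (\lambda )y + \phi (d), \qquad \text{where } c(g,\hat{y} ) = (d,\lambda ) .
\end{equation}

Since $\phi (h)^{-1} \phi (k) = \phi (h^{-1} k)$ for $h,k\in K$, we have $(\bar{g} y)(\phi (k)) = (g\hat{y} )(k)$ for every $k\in K$. Every pattern on $K^2$ is the restriction of some $\hat{y}$, so (b) shows that $g\mapsto\bar{g}$ is injective on $\Omega$. Now let $g,h\in\Omega$ and put $z = \bar{h} y$. The same identity and (a) give $c(g,\hat{z} ) = c(g,h\hat{y} )$. The cocycle identity for $c$ and the multiplicativity of $\phi$ then yield $\bar{g} \bar{h} y = \overline{gh} \, y$. The identity of $G_H$ goes to the identity map, so $\bar{g}$ is a permutation of the finite set $(\Fb_2^3 )^Q$ for every $g\in\Omega$, and hence for every $g\in\Omega^2$.
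\end{proof}

The next lemma adapts the wreath product construction of Neumann and Neumann \cite{NeuNeu59}.

\begin{lemma}\label{L-embedding}
Every countable LEF group $L$ embeds into the commutator subgroup of an infinite finitely generated LEF group.
\end{lemma}

\begin{proof}
Embed $L$ into an algebraic ultraproduct, along a free ultrafilter, of finite alternating groups $A_j$ of degree at least five. Enumerate $L$ as $g_1 ,g_2 ,\dots$, allowing repetitions, and represent $g_i$ by a sequence $(g_{ij} )_j$. Every element of $A_j$ is a commutator \cite{Ore51}, so we may write $g_{ij} = [a_{ij} ,b_{ij} ]$.

Consider the finite group $Q_j = A_j \wr (\Zb /2^{j+2} \Zb )$, and let $t_j \in Q_j$ be the generator that shifts positions by one. Let $a_j$ be the element of the base group with entry $a_{ij}$ at position $2^i$ for $1\leq i\leq j$ and trivial entries elsewhere. Define $b_j$ in the same way, with entry $b_{ij}$ at position $-2^i$. The equation $2^l + 2^{l'} = 2^{i+1}$ forces $l = l' = i$. Thus, for $i\leq j$, the supports of $t_j^{-2^i} a_j t_j^{2^i}$ and $t_j^{2^i} b_j t_j^{-2^i}$ can meet only at position $0$. Their commutator is therefore $g_{ij}$, placed at position $0$.

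Let $H$ be the subgroup of the ultraproduct of the groups $Q_j$ generated by $(a_j )$, $(b_j )$, and $(t_j )$. It is LEF, and its commutator subgroup contains the copy of $L$ at position $0$. It is infinite because $(t_j )$ has infinite order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-LEF}]
We have seen that $D\rtimes\Lambda = R^3 \rtimes\EL_3 (R)$ has property (T). Identify $M$ with $R^3$ by means of the coordinate functionals. The transpose of convolution by $a\in R$ is convolution by $a^*$, where $a^* (h) = a(h^{-1} )$. So the action of $\Lambda$ on $M$ is the standard action composed with the automorphism $\lambda\mapsto (\lambda^* )^{-1}$ of $\Lambda$. Thus $M\rtimes\Lambda$ also has property (T). The group $(M\times D)\rtimes\Lambda$ is the product of these two Kazhdan subgroups, and so it has property (T). By Theorem~\ref{T-main}, so does $G_H$.

Every elementary matrix in $\Lambda$ is a commutator of two others, so $\Lambda$ is perfect. By Lemma~\ref{L-abelian}, $G_H$ is equal to the alternating group of the action and is therefore simple. It is infinite since it contains $D$. By Lemma~\ref{L-LEF} it is LEF whenever $H$ is.

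By Whitehead's lemma, $\diag (h,h^{-1} ,1)\in\Lambda$ for all $h\in H$. Consequently the map $h\mapsto\diag (h,1,1)$ embeds $[H,H]$ into $\Lambda\subseteq G_H$. Together with Lemma~\ref{L-embedding}, this proves the embedding statement.

There are continuum many isomorphism classes of finitely generated residually finite groups \cite{Neu37}, while a countable group has only countably many finitely generated subgroups. Hence the groups $G_H$ with $H$ LEF fall into continuum many isomorphism classes. Being infinite and simple they are ICC, and so each $\sL G_H$ is a II$_1$ factor with property (T) \cite{ConJon85}. By a theorem of Popa (Section~4 of \cite{Pop07}), the map $G\mapsto\sL G$ is at most countable-to-one on isomorphism classes of ICC Kazhdan groups. This gives the last assertion.
\end{proof}

\section{Finite alternating groups and expansion}\label{S-expander}

A sequence of groups $L_m$ with generating families indexed by a finite set $S$ {\it converges} to $(G,S)$ if each word in $S$ is, for all large $m$, trivial in $L_m$ exactly when it is trivial in $G$. Suppose that $G$ has property (T). By Theorem~6.7 of \cite{Sha00}, finitely many of its relations already define a Kazhdan group on the generators $S$. This Kazhdan group surjects onto $L_m$ for all large $m$. If the groups $L_m$ are finite and $|L_m |\to\infty$, it follows that their Cayley graphs are expanders (Section~6.1 of \cite{BekHarVal08}).

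\begin{proof}[Proof of Theorem~\ref{T-expander}]
In the proof of Lemma~\ref{L-LEF}, take $H = \Zb$ and let $\phi$ be reduction modulo $m$. For each $g\in G_\Zb$ and all large $m$, formula (\ref{E-finite}) defines a permutation $\bar{g}$ of $\Fb_2^{I_m}$, where $I_m = \{ 1,2,3\}\times\Zb /m\Zb$. Enlarging $K$ does not change this permutation. Let $S_m = (\bar{s} )_{s\in S}$ and let $L_m$ be the group that it generates. Taking $\Omega$ to be larger and larger balls shows that $(L_m ,S_m )$ converges to $(G_\Zb ,S)$. It also shows that, for each fixed $g$, we have $\bar{g} \in L_m$ for all large $m$. By Theorem~\ref{T-LEF} and the discussion above, it remains to prove that $L_m = \Alt (\Fb_2^{I_m} )$ for all large $m$.

Each element of $S$ is a product of commutators in $G_\Zb$. Hence $L_m$ is perfect for large $m$, and so it consists of even permutations.

Write $\Fb_2 [\Zb ] = \Fb_2 [t,t^{-1} ]$. For large $m$ the group $L_m$ contains the coordinate shifts given by $\diag (t,t^{-1} ,1)$ and $\diag (1,t,t^{-1} )$. It also contains $\Sym (\Fb_2^J )$ for $J = \{ 1,2,3\}\times\{ 0,1\}$. Conjugating transpositions of coordinates in $J$ by the shifts, we obtain transpositions that generate all permutations of the coordinates. Thus $L_m$ contains $\Sym (\Fb_2^J )$ for every $J\subseteq I_m$ with $|J| = 6$. In particular it contains all invertible affine maps.

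We now show by induction on $|J|\geq 6$ that $L_m$ contains $\Alt (\Fb_2^J )$. Let $|J|\geq 7$ and write $J = J_0 \sqcup\{ i,j\}$. Choose $a,b\in\Alt (\Fb_2^{J_0} )$ such that $[a,b]$ is a $3$-cycle. By induction, $L_m$ contains the map that applies $a$ when $x_i = 0$ and acts trivially otherwise. It likewise contains the map that applies $b$ when $x_j = 0$ and acts trivially otherwise. The commutator of these two maps is a $3$-cycle of $\Fb_2^J$. The group $L_m \cap\Sym (\Fb_2^J )$ is $2$-transitive, and so it contains $\Alt (\Fb_2^J )$ by Jordan's theorem. Taking $J = I_m$ completes the proof.
\end{proof}

\end{document}
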